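\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vect}{Vec}

\begin{document}
\title{Turaev-Viro invariants and positive state sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which 3-dimensional TQFTs can be computed by lattice models with nonnegative, reflection invariant local weights. An invariant $Z$ of closed oriented 3-manifolds with $Z(S^1\times S^2)=1$ is a limit of such state sums if and only if $Z(M)=|\Hom(\pi_1M,G)|/|G|$ for a finite group $G$. We deduce that the Reshetikhin-Turaev invariant of a unitary modular category is such a limit exactly when the category is the Drinfeld center of $\Vect_G$ for some $G$.
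\end{abstract}
\maketitle

\section*{Introduction}
Kirillov and Balsam \cite{KB,Ba2,Ba3}, and independently Turaev and Virelizier \cite{TV}, proved that the Reshetikhin-Turaev theory of a Drinfeld center can be computed on a lattice. For a spherical fusion category $\C$ with center $\ZZ(\C)$,
\begin{equation}\label{e:tvrt}
Z_{RT,\ZZ(\C)}=Z_{TV,\C}.
\end{equation}
The right side is a sum, over labelings of a triangulation, of products of local weights. It therefore looks like the partition function of a model of statistical mechanics. Usually it is not one, because $6j$-symbols need not be nonnegative. In this paper we determine when this can be repaired by passing to a different lattice model.

One family of examples is classical. Lattice gauge theory with a finite group $G$ has nonnegative weights, and on a closed connected 3-manifold it computes
\begin{equation}\label{e:gauge}
Z_G(M)=\frac{|\Hom(\pi_1M,G)|}{|G|}.
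\end{equation}
We prove that there are no others: \emph{an invariant $Z$ with $Z(S^1\times S^2)=1$ is a limit of positive state sums if and only if $Z=Z_G$ for some $G$} (Theorem~\ref{t:main2}). For a unitary modular category $\B$, the invariant $Z_{RT,\B}$ is such a limit if and only if $\B\simeq\ZZ(\Vect_G)$ for some $G$ (Theorem~\ref{t:cat}).

The class of models is large. The labels may lie in any measure space, and the weights may depend on the nearby geometry. They need not satisfy any Pachner identity. The model need not even be topological, since we only ask that the partition functions converge, for instance under refinement of the lattice. We do assume that the weight of a simplex depends only on the labels of its faces, and not on the orientation. This is the form that a unitary Turaev-Viro sum takes when its weights are real.

In physics the question is known as the \emph{intrinsic sign problem}, because Monte Carlo sampling requires nonnegative weights. Hastings \cite{Ha} found an obstruction for the double semion model, and Ringel and Kovrizhin \cite{RK} found one for chiral phases. Smith, Golan and Ringel \cite{SGR} observed that positivity should force Dehn twists to act by permutations, and obtained a condition on the twists of the simple objects. Seo et al.\ \cite{Se} gave a test by higher Gauss sums. These are necessary conditions, read off from the torus. We use surfaces of all genera and obtain a classification. The price is that our models must be defined on all 3-manifolds, so we make no claim about Hamiltonians given only on a flat lattice. Nor is there a conflict with \cite{Sh}, where twisted gauge theories are simulated with local terms that are not all of one sign. A model for our statement is the characterization of graph homomorphism functions by Freedman, Lov\'asz and Schrijver \cite{FLS}.

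The main difficulty is to find $G$. Positivity gives each state space a distinguished basis, so a surface in a closed 3-manifold carries a random label. A handlebody contains several parallel copies of itself, and their labels must agree. This allows us to pass one handlebody through another, and shows that the labels behave like flat connections. The group then appears from the action of handle slides on the labels.

Section~\ref{s:sums} contains the definitions and shows that a limit of positive state sums is a TQFT with nonnegative matrices. Section~\ref{s:main} classifies the invariants of such TQFTs. In Section~\ref{s:cat} we combine this with \eqref{e:tvrt} to pass from invariants to categories.

\section{Positive state sums}\label{s:sums}
All manifolds are compact and orientable. As usual in dimension three, we pass freely between PL and smooth structures.

\begin{definition}
A \emph{lattice} is a triangulated 3-manifold whose vertices are colored by $0,1,2,3$ so that adjacent vertices have different colors. The \emph{$r$-neighborhood} of a simplex is its $r$-fold iterated closed star.
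\end{definition}
The barycentric subdivision of a regular cell decomposition, colored by dimension, is a lattice.

\begin{definition}\label{d:sum}
A \emph{positive state sum} $W$ of range $r$ consists of a $\sigma$-finite measure space $Y$ of labels and, for each simplex $\sigma$ of each closed lattice, a measurable function
\[
w_\sigma:\prod_{\tau\subseteq\sigma}Y\longrightarrow[0,\infty).
\]
We require that a color preserving isomorphism of $r$-neighborhoods taking $\sigma$ to $\sigma'$ identify $w_\sigma$ with $w_{\sigma'}$, whether or not it preserves orientation. The partition function of a closed lattice $T$ is the integral over all labelings of its simplices,
\[
Z_W(T)=\int\prod_\sigma w_\sigma .
\]
\end{definition}

\begin{definition}
An invariant $Z$ of closed connected oriented 3-manifolds is a \emph{limit of positive state sums} if there are positive state sums $W_n$, of a common range, such that $Z_{W_n}(T)\to Z(M)$ for every $M$ and every lattice $T$ on $M$.
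\end{definition}
We extend $Z$ multiplicatively to disconnected manifolds.

\begin{example}\label{x:gauge}
Orient the edges by their colors and label them by elements of a finite group $G$. Give a triangle weight $1$ if its holonomy is trivial and $0$ otherwise, and give each vertex weight $1/|G|$. The partition function is $Z_G$ on every lattice.
\end{example}

\begin{example}
Let $W$ be a positive state sum and let $T^{(n)}$ be the $n$-th barycentric subdivision of $T$. Then $T\mapsto Z_W(T^{(n)})$ is a positive state sum of the same range: the new label of $\sigma$ is the list of labels of the small simplices interior to $\sigma$. The same holds for other subdivision rules, and we may also multiply by positive local normalizing factors. So the definition includes continuum limits of spin systems and of lattice gauge theories with compact Lie groups.
\end{example}

\begin{remark}
If the weights could depend on orientation, every nonnegative invariant would be a limit. Indeed, fix a connected oriented lattice $T_0$ and use its simplices as labels. Local weights can then force a labeling to be a simplicial map preserving colors, orientations and edge degrees, that is, a covering. They can give a $k$-sheeted covering the weight $\epsilon^k$. Take $m$ disjoint copies of this model and let $\epsilon\to0$ with $m\epsilon$ fixed. Among connected lattices, the limit is supported on $T_0$. Sums of such models approximate any nonnegative function.
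\end{remark}

We now describe the structure that survives in the limit.

\begin{definition}
A \emph{positive TQFT} assigns a finite set $X(\Sigma)$ of \emph{labels} to each closed surface, and a function $Z(N):X(\partial N)\to[0,\infty)$ to each 3-manifold, subject to the following conditions.
\begin{enumerate}
\item Both assignments are natural under all homeomorphisms, and isotopic homeomorphisms act in the same way. Also $X(\Sigma\sqcup\Sigma')=X(\Sigma)\times X(\Sigma')$.
\item If $N$ is obtained by gluing $N_1$ and $N_2$ along a closed, possibly empty, surface $\Sigma$, then
\[
Z(N)(x_1,x_2)=\sum_{x\in X(\Sigma)}Z(N_1)(x_1,x)\,Z(N_2)(x,x_2).
\]
\item $Z(\Sigma\times I)(x,y)=\delta_{x,y}$.
\end{enumerate}
\end{definition}
In particular $|X(\Sigma)|=Z(\Sigma\times S^1)$.

\begin{theorem}\label{t:limit}
Every limit of positive state sums is the invariant of closed manifolds of a positive TQFT.
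\end{theorem}
\begin{proof}
Let $Z=\lim Z_{W_n}$, where the $W_n$ have range $r$. All limits below are taken along a fixed nonprincipal ultrafilter.

For a triangulated closed surface $K$, give $K\times[0,r+1]$ the product cell structure, with the interval divided at the integers. Call a lattice $N$ \emph{collared} if near its boundary it is the barycentric subdivision of such a collar. Every 3-manifold with triangulated boundary $K$ carries a collared lattice. Compute the weights of its simplices in the double of $N$. They do not change if $N$ is glued to any other collared lattice.

Let $\HH_n(K)$ be the real $L^2$-space of labelings of the barycentric subdivision of $K$. Define a function of the boundary labels by integrating over the interior labels:
\[
a_n(N)=\prod_{\sigma\subset\partial N}w_\sigma^{1/2}\int\prod_{\sigma\not\subset\partial N}w_\sigma\ \ge\ 0 .
\]
By Tonelli's theorem, gluing lattices corresponds to contracting these functions. The numbers $\|a_n(N)\|^2$ converge to the value of $Z$ on the double of $N$, so $a_n(N)\in\HH_n(K)$ for large $n$. If $N$ and $N'$ are homeomorphic relative to their common boundary, then
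\begin{equation}\label{e:inv}
\|a_n(N)-a_n(N')\|^2=Z_{W_n}(N\cup N)-2Z_{W_n}(N\cup N')+Z_{W_n}(N'\cup N')\longrightarrow0,
\end{equation}
because the three closed manifolds are homeomorphic.

Let $K$ be connected, and let $T_n$ be the operator on $\HH_n(K)$ given by the cylinder $K\times[0,2r+2]$. It is a Hilbert-Schmidt operator with a symmetric nonnegative kernel. By \eqref{e:inv}, $\|T_n^2-T_n\|_{HS}\to0$. Let $P_n$ be the spectral projection of $T_n$ for the eigenvalues greater than $1/2$. Then
\[
\|T_n-P_n\|_{HS}\le2\|T_n^2-T_n\|_{HS}\longrightarrow0 .
\]
Hence the rank of $P_n$ is eventually equal to $d=\lim\|T_n\|_{HS}^2=Z(K\times S^1)$.

We claim that the range of $P_n$ has an approximately orthonormal basis of almost nonnegative vectors. The argument is the standard one for positive projections. The ultraproduct of the spaces $\HH_n(K)$ is a Hilbert space with an order and an absolute value, both defined pointwise. On it, $P=(P_n)=(T_n)$ is an orthogonal projection of rank $d$ that preserves nonnegative vectors. If $Pv=v$, then $P|v|\ge|v|$. Since $P$ is a projection, comparing norms gives $P|v|=|v|$. So the range of $P$ is closed under pointwise minimum, and it is spanned by the extreme rays of its cone of nonnegative vectors. If $e$ and $f$ lie on different extreme rays, then $\min(e,f)$ is proportional to both, so it vanishes. Thus $|e-f|=e+f$, and $e$ is orthogonal to $f$.

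Let $X(K)$ be the set of extreme rays, and represent their unit vectors by sequences $e_{n,x}\ge0$. We have shown that
\[
\langle e_{n,x},e_{n,y}\rangle\longrightarrow\delta_{x,y},\qquad
\Big\|T_n-\sum_xe_{n,x}\otimes e_{n,x}\Big\|_{HS}\longrightarrow0 .
\]
For disconnected $K$ take products. Now put
\[
Z(N)(x)=\lim\,\langle a_n(N),e_{n,x}\rangle\ge0 .
\]
By \eqref{e:inv}, this does not depend on the lattice inside $N$. Attaching cylinders to $N$ and using \eqref{e:inv} again gives $a_n(N)=\sum_xZ(N)(x)e_{n,x}+o(1)$. Contraction is continuous in the $L^2$-norms, so conditions (2) and (3) follow.

Finally, a homeomorphism $f$ of triangulated surfaces gives a nonnegative matrix $U_f$, that of its mapping cylinder. It depends only on the isotopy class of $f$. We have $U_{fg}=U_fU_g$ and $U_f^{-1}=U_{f^{-1}}=U_f^t$. A nonnegative orthogonal matrix is a permutation matrix. These permutations identify the sets $X(K)$ for different triangulations of a surface, and give (1).
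\end{proof}

\section{Handlebodies and finite groups}\label{s:main}
This section is devoted to the following theorem.

\begin{theorem}\label{t:main}
If a positive TQFT has $Z(S^1\times S^2)=1$, then there is a finite group $G$ such that $Z(M)=Z_G(M)$ for every closed connected $M$.
\end{theorem}

Fix such a theory. The set $X(S^2)$ is a single point, so $b=Z(B^3)$ is a number, and filling in a boundary sphere multiplies $Z$ by $b$. Since $Z(S^1\times S^2)\ne0$, we have $b>0$. Put $D=b^{-2}$. For closed connected $M$,
\begin{equation}\label{e:sum}
Z(N\#M)=D\,Z(M)\,Z(N).
\end{equation}
For a handlebody $H$, let $X(H)\subset X(\partial H)$ be the support of $Z(H)$.

\subsection*{Compressions}
A \emph{cut system} on a closed connected surface $\Sigma$ is a set $\Gamma$ of disjoint simple closed curves with connected complement. Attaching 2-handles to $\Sigma\times I$ along $\Gamma$ gives a cobordism from $\Sigma$ to a surface $\Sigma_\Gamma$. Let $h_\Gamma$ be its matrix, with rows indexed by $X(\Sigma)$ and columns by $X(\Sigma_\Gamma)$. Let $X_\Gamma\subset X(\Sigma)$ be the set of nonzero rows. In gauge theory, it consists of the connections with trivial holonomy along $\Gamma$.

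\begin{lemma}\label{l:comp}\
\begin{enumerate}
\item $h_\Gamma^th_\Gamma=D^{|\Gamma|}\,\mathrm{Id}$. For each $y\in X_\Gamma$ there is exactly one $x=\pi_\Gamma(y)$ with $h_\Gamma(y,x)>0$.
\item If $\Gamma=\Gamma_1\sqcup\Gamma_2$, then $h_\Gamma=h_{\Gamma_1}h_{\Gamma_2}$, where $\Gamma_2$ is viewed on $\Sigma_{\Gamma_1}$. Thus $y\in X_\Gamma$ if and only if $y\in X_{\Gamma_1}$ and $\pi_{\Gamma_1}(y)\in X_{\Gamma_2}$.
\item $X_\Gamma=\bigcap_{\gamma\in\Gamma}X_\gamma$. This set does not change if one curve of $\Gamma$ is slid over another.
\end{enumerate}
\end{lemma}
\begin{proof}
Two copies of the cobordism glued along $\Sigma$ form the connected sum of $\Sigma_\Gamma\times I$ with $|\Gamma|$ copies of $S^1\times S^2$. So \eqref{e:sum} gives the formula in (1). Orthogonal nonnegative columns have disjoint supports, which gives the rest of (1). Part (2) follows by attaching the handles in two stages.

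For (3), note that $p_\Gamma=h_\Gamma h_\Gamma^t$ is the matrix of the manifold obtained from $\Sigma\times I$ by surgery on $\Gamma\times\{1/2\}$ with the surface framing. Moving the curves to different heights gives $p_\Gamma=\prod_\gamma p_\gamma$. Hence $p_\Gamma(y,y)\ge\prod_\gamma p_\gamma(y,y)$, and so $\bigcap X_\gamma\subset X_\Gamma$. The opposite inclusion follows from (2). A slide does not change the cobordism relative to $\Sigma$.
\end{proof}

\subsection*{Moving handlebodies}
Let $e_i:H_i\to M$ be disjoint embeddings of handlebodies in a closed manifold, and let $E$ be their exterior. Their \emph{joint weight} is
\[
w_{e_1,\dots,e_m}(x_1,\dots,x_m)=Z(E)(x_1,\dots,x_m)\prod_iZ(H_i)(x_i),\qquad x_i\in X(\partial H_i).
\]
It is unchanged by isotopies through disjoint embeddings, and summing over $x_i$ deletes $e_i$. In the next lemma, the isotopy is allowed to pass one handlebody through the other.

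\begin{lemma}\label{l:move}
If $e,f:H\to M$ are isotopic embeddings with disjoint images, then $w_{e,f}(x,y)=0$ unless $x=y$.
\end{lemma}
\begin{proof}
Write $H$ as the product of a surface with boundary and an interval. Shrinking $H$ into three disjoint layers gives disjoint embeddings $i_0,i_1,i_2$ of $H$ into its interior. Each is isotopic to the identity and has a product as its exterior. Put $f_k=f\circ i_k$.

We first show that $w_{f_1,f_2}$ is supported on the diagonal. Let $E$ be the exterior of $i_1(H)\cup i_2(H)$ in $H$. Filling in $i_2(H)$ gives a cylinder, so
\[
\sum_{y_2}Z(E)(y,y_1,y_2)\,Z(H)(y_2)=\delta_{y,y_1}.
\]
All terms are nonnegative. Hence $Z(E)(y,y_1,y_2)Z(H)(y_1)Z(H)(y_2)$ vanishes unless $y_1=y$, and by symmetry unless $y_2=y$. This proves the claim. The same argument applies to $w_{f_0,f_1}$.

Let $e'$ be any embedding disjoint from $f_1$ and $f_2$. By positivity, $w_{e',f_1,f_2}(x,y_1,y_2)$ also vanishes unless $y_1=y_2$. Summing over $y_2$ or over $y_1$, we get
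\begin{equation}\label{e:switch}
w_{e',f_1}=w_{e',f_2}.
\end{equation}

Now choose an isotopy $e_s$ from $e$ to $f_0$. In general position, the moving spine meets the spines of $f_1$ and $f_2$ at finitely many times, and never meets both at once. Shrink all the handlebodies to thin neighborhoods of their spines. We can then subdivide the time interval so that $e_s$ misses both $f_1$ and $f_2$ at each subdivision point, and misses one of them, say $f_k$, throughout each subinterval. On that subinterval $w_{e_s,f_k}$ is constant. At the subdivision points we may change $k$ by \eqref{e:switch}. Therefore $w_{e,f}=w_{e,f_1}=w_{f_0,f_1}$, which is supported on the diagonal.
\end{proof}

From now on handlebodies are oriented and carry a spin structure. By \cite{Jo}, the spin structure is encoded by a quadratic form $q$ on $H_1(\partial H;\mathbb{Z}/2)$. We have $q(\gamma)=0$ whenever the simple closed curve $\gamma$ bounds a disk in a spin 3-manifold containing $H$. A \emph{spin homeomorphism} preserves the orientation and the spin structure.

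We need a theorem of Laudenbach \cite{La}; see also \cite{BBP}. An orientation preserving diffeomorphism of $\#^g(S^1\times S^2)$ that induces an inner automorphism of $\pi_1$ is isotopic to a product of twists along some of the $g$ standard spheres, each used at most once. The twist along a sphere changes every spin structure by the class dual to that sphere. So if the diffeomorphism also preserves a spin structure, it is isotopic to the identity.

\begin{lemma}\label{l:out}
A spin homeomorphism $\phi$ of $H$ that induces an inner automorphism of $\pi_1H$ acts trivially on $X(H)$.
\end{lemma}
\begin{proof}
Let $M$ be the double of $H$. The inclusion $H\subset M$ is an isomorphism on $\pi_1$ and gives a bijection of spin structures. By Laudenbach's theorem, the double of $\phi$ is isotopic to the identity. So the embeddings $i_1$ and $i_2\circ\phi$ of $H$ in $M$ are isotopic. By Lemma~\ref{l:move}, their joint weight is supported on the diagonal. On the other hand,
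\[
w_{i_1,i_2\circ\phi}(x,y)=w_{i_1,i_2}(x,\phi y)=\delta_{x,\phi y}\,Z(H)(x)^2 .
\]
Hence $\phi y=y$ for all $y\in X(H)$.
\end{proof}

\subsection*{Adding a handle}
Let $H^+=H\natural V$ be the boundary connected sum of $H$ with a solid torus $V$ with meridian $\alpha$ and longitude $\beta$. Extend the spin structure by $q(\beta)=0$. Compressing $\partial H^+$ along either curve gives back $\partial H$. The 2-handle along $\beta$ cancels the 1-handle, so
\begin{equation}\label{e:cancel}
Z(H^+)=h_\alpha Z(H),\qquad h_\alpha^th_\beta=\mathrm{Id}.
\end{equation}
It follows that $\pi_\alpha=\pi_\beta$ on $X_\alpha\cap X_\beta$, and that $X(H^+)$ is the disjoint union of the sets $A_x=\pi_\alpha^{-1}(x)$ for $x\in X(H)$. By Lemma~\ref{l:comp}(1),
\begin{equation}\label{e:mass}
\sum_{y\in A_x}h_\alpha(y,x)^2=D .
\end{equation}

\begin{lemma}\label{l:base}
For $x\in X(H)$, the set $A_x\cap X_\beta$ is a single point $\tilde x$, and $h_\alpha(\tilde x,x)=1$.
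\end{lemma}
\begin{proof}
The set is nonempty by \eqref{e:cancel}. Let $M=H\cup H'$ be the double of $H$. Let $e$ embed $H^+$ in the interior of $H$, with exterior the 2-handle cobordism along $\beta$. A graph can be pushed off the spine of $H$, so $e$ is isotopic in $M$ to an embedding $e'$ into the interior of $H'$. Let $E'$ be its exterior in $H'$. Cutting along $\partial H$ gives
\[
w_{e,e'}(y,y')=\sum_{z\in X(\partial H)}\big[h_\beta(y,z)Z(H^+)(y)\big]\,\big[Z(E')(z,y')Z(H^+)(y')\big].
\]
Take $z=x$. The second bracket sums over $y'$ to $Z(H)(x)>0$, so it is positive for some $y'$. The first bracket is positive for every $y\in A_x\cap X_\beta$. By Lemma~\ref{l:move}, every such $y$ equals $y'$. This proves uniqueness.

Now \eqref{e:cancel} reads $h_\alpha(\tilde x,x)h_\beta(\tilde x,x)=1$. There is a homeomorphism of $\partial H^+$, supported in the punctured torus, that exchanges $\alpha$ and $\beta$. It exchanges $h_\alpha$ and $h_\beta$, so it fixes $\tilde x$ by uniqueness. Hence the two factors are equal, and both are $1$.
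\end{proof}

\subsection*{The group of a label}
Put $F=\pi_1H$, so that $\pi_1H^+=F*\langle t\rangle$ with $t$ the class of $\beta$. Let $H_\circ$ be a slightly shrunken copy of $H$. A homeomorphism of $H^+$ that is the identity on $H_\circ$ preserves $h_\alpha$, and hence each set $A_x$. It is a spin homeomorphism exactly when $q$ vanishes on the image of $\beta$.

Each $u\in F$ is represented by a loop in $\partial H$. It gives two spin homeomorphisms of $H^+$ that are the identity on $H_\circ$.
\begin{itemize}
\item Slide one foot of the new 1-handle around the loop, and compose with the twist along $\alpha$ if this is needed to restore $q$. The result $\lambda_u$ induces $t\mapsto tu$.
\item Slide the whole solid torus $V$ around the loop. For the appropriate direction, the result $c_u$ induces $t\mapsto u^{-1}tu$. It preserves $\beta$, so it fixes $\tilde x$.
\end{itemize}
By Lemma~\ref{l:out}, their actions on $X(H^+)$ depend only on the induced automorphisms of $\pi_1$. In particular, on $X(H^+)$ we have
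\[
\lambda_u\lambda_v=\lambda_{uv},\qquad c_v\lambda_uc_v^{-1}=\lambda_{vuv^{-1}} .
\]
Therefore
\[
K_x=\{u\in F:\lambda_u\tilde x=\tilde x\}=\{u\in F:\lambda_u\tilde x\in X_\beta\}
\]
is a normal subgroup of $F$. Put $G_x=F/K_x$. The construction used only the disk along which $V$ is attached, which is unique up to isotopy. So $K_{\phi x}=\phi_*K_x$ for every spin homeomorphism $\phi$.

\begin{lemma}\label{l:group}
Let $x\in X(H)$ and $y\in A_x$.
\begin{enumerate}
\item $|G_x|\le D$.
\item Let $\gamma\subset\partial H$ be a nonseparating simple closed curve with $q(\gamma)=0$. Then $x\in X_\gamma$ if and only if the class of $\gamma$ lies in $K_x$.
\item $K_y\cap F=K_x$. Thus $G_x$ is a subgroup of $G_y$.
\item For $u\in F$, we have $tu\in K_y$ if and only if $y=\lambda_u\tilde x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The orbit of $\tilde x$ has $|G_x|$ elements. By Lemma~\ref{l:base}, each contributes $1$ to \eqref{e:mass}.

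(2) Attach $V$ away from $\gamma$. Let $\delta$ be a band sum of $\beta$ and $\gamma$, along a band missing $\alpha$. It represents $tu$, with $u$ conjugate to $\gamma^{\pm1}$, and $q(\delta)=q(\beta)+q(\gamma)=0$. Slide a foot of the handle back along $\beta$ and out along $\delta$, and then twist along $\alpha$ a suitable number of times. This carries $\beta$ to $\delta$. It is a spin homeomorphism because $q(\delta)=0$, and so it acts as $\lambda_u$. Consequently $A_x\cap X_\delta=\{\lambda_u\tilde x\}$, and $u\in K_x$ if and only if $\tilde x\in X_\delta$. Since $\tilde x\in X_\beta$, Lemma~\ref{l:comp} gives
\[
\tilde x\in X_\delta\iff\tilde x\in X_{\{\beta,\delta\}}=X_{\{\beta,\gamma\}}\iff x=\pi_\beta(\tilde x)\in X_\gamma .
\]

(3) Attach a second solid torus $V'$, with longitude $\beta'$, to $\partial H$ away from $V$. Use it to define both $\tilde y\in X(H\natural V\natural V')$ and $\tilde x\in X(H\natural V')$. By Lemma~\ref{l:comp}, a label $z\in X_\alpha$ lies in $X_{\beta'}$ if and only if $\pi_\alpha(z)$ does. Hence $\pi_\alpha(\tilde y)=\tilde x$. For $u\in F$, the slide $\lambda_u$ of $V'$ can be performed away from $V$, so it commutes with $\pi_\alpha$. Therefore $\lambda_u\tilde y\in X_{\beta'}$ if and only if $\lambda_u\tilde x\in X_{\beta'}$.

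(4) Apply (2) to the curve $\beta\subset\partial H^+$. It shows that $t\in K_y$ if and only if $y\in X_\beta$, that is, $y=\tilde x$. Now replace $y$ by $\lambda_u^{-1}y$ and use the naturality of $K_y$.
\end{proof}

\subsection*{Counting labels}
We can now finish the argument.

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:group}(1), we may choose a spin handlebody $H_0$ and a label $x_0\in X(H_0)$ for which $G=G_{x_0}$ has the largest possible order.

Let $M$ be closed and connected. Choose an orientation, a spin structure and a Heegaard splitting $M=H\cup H'$ of genus $g$. Write $H=V_1\natural\cdots\natural V_g$, with meridians $\alpha_j$ and with longitudes $t_j$ on which $q$ vanishes. Let $\Gamma=\{\gamma_1,\dots,\gamma_g\}\subset\partial H$ be a system of meridians of $H'$. Then $q(\gamma_j)=0$, and
\[
\pi_1M=\langle t_1,\dots,t_g\mid\gamma_1,\dots,\gamma_g\rangle .
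\]

Put $U_j=H_0\natural V_1\natural\cdots\natural V_j$, where $H_0$ is attached to $H$ away from all these curves. Let $L_j\subset X(U_j)$ be the set of labels that compress to $x_0$ along $\alpha_1,\dots,\alpha_j$. For $x\in L_j$, Lemma~\ref{l:group}(3) gives an inclusion $G\subset G_x$. It is an equality by the choice of $x_0$. So $x$ determines a homomorphism $\rho_x:\pi_1U_j\to G$ with kernel $K_x$, extending $\rho_{x_0}$.

Suppose $j<g$ and $y\in A_x\subset L_{j+1}$. Since $G_y=G_x$, there is $u\in\pi_1U_j$ with $t_{j+1}u\in K_y$. By Lemma~\ref{l:group}(4), $y=\lambda_u\tilde x$. Thus $A_x$ is the orbit of $\tilde x$. This has two consequences. First, $h_{\alpha_{j+1}}(y,x)=1$ for all $y\in A_x$. Second, the map $y\mapsto\rho_y(t_{j+1})=\rho_x(u)^{-1}$ is a bijection from $A_x$ to $G$. By induction,
\begin{equation}\label{e:bij}
L_g\longrightarrow G^g,\qquad x\longmapsto(\rho_x(t_1),\dots,\rho_x(t_g))
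\end{equation}
is a bijection. Moreover, for $\Lambda=\{\alpha_1,\dots,\alpha_g\}$, the column $h_\Lambda(\cdot,x_0)$ is the characteristic function of $L_g$.

There is a homeomorphism of $\partial U_g$ that takes $\Lambda$ to $\Gamma$ and is the identity on the part coming from $\partial H_0$. So the column $h_\Gamma(\cdot,x_0)$ also has all its entries equal to $0$ or $1$. The two compression cobordisms glue along $\partial U_g$ to $(\partial H_0\times I)\#M$. By \eqref{e:sum},
\[
h_\Lambda^th_\Gamma=D\,Z(M)\,\mathrm{Id}.
\]
The vanishing of the off-diagonal entries shows that $\pi_\Gamma(x)=x_0$ for every $x\in L_g\cap X_\Gamma$. The diagonal entry at $x_0$ therefore gives
\[
D\,Z(M)=|L_g\cap X_\Gamma| .
\]
By Lemmas~\ref{l:comp}(3) and~\ref{l:group}(2), a label $x\in L_g$ lies in $X_\Gamma$ if and only if $\rho_x(\gamma_j)=1$ for all $j$. Together with \eqref{e:bij}, this gives $D\,Z(M)=|\Hom(\pi_1M,G)|$. The case $M=S^1\times S^2$ shows that $D=|G|$.
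\end{proof}

Theorems~\ref{t:limit} and~\ref{t:main}, with Example~\ref{x:gauge} for the converse, give our main result.

\begin{theorem}\label{t:main2}
Let $Z$ be an invariant of closed connected oriented 3-manifolds with $Z(S^1\times S^2)=1$. Then $Z$ is a limit of positive state sums if and only if $Z=Z_G$ for some finite group $G$.
\end{theorem}

There are only countably many lattices, so a diagonal argument turns this into a finite statement. If such a $Z$ is not of the form $Z_G$, then for each $r$ there are $\epsilon>0$ and finitely many lattices with the following property. Every positive state sum of range $r$, whatever its space of labels, differs from $Z$ by at least $\epsilon$ on one of them.

\section{Modular categories}\label{s:cat}
It remains to identify the categories whose invariants occur in Theorem~\ref{t:main2}. We work over $\mathbb{C}$ and assume that all simple objects $a$ have positive dimension $d_a$, as they do in a unitary category.

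\begin{theorem}\label{t:cat}
Let $\B$ be a modular category and $\C$ a spherical fusion category, both with positive dimensions.
\begin{enumerate}
\item $Z_{RT,\B}$ is a limit of positive state sums if and only if $\B$ is ribbon equivalent to $\ZZ(\Vect_G)$ for some finite group $G$.
\item $Z_{TV,\C}$ is a limit of positive state sums if and only if $\C$ is Morita equivalent to $\Vect_G$ for some finite group $G$.
\end{enumerate}
\end{theorem}

We first fix the normalization; see \cite{Tu,BK} for details. Let $\theta_a$ be the twists, and put
\[
\DD=\Big(\sum_ad_a^2\Big)^{1/2},\qquad s_a=\frac{d_a}{\DD},\qquad\kappa=\frac1\DD\sum_ad_a^2\theta_a .
\]
Then $|\kappa|=1$. Suppose $M$ is obtained by surgery on a link with $m$ components and signature $\sigma$. Then $Z_{RT,\B}(M)$ is $\kappa^{-\sigma}\DD^{-m-1}$ times the evaluation of the link with each component colored by $\sum d_a\,a$. In particular $Z_{RT,\B}(S^1\times S^2)=1$. If $\kappa=1$, the theory has no gluing anomaly. We write $J_L$ for the invariant of a framed oriented link $L$ in a closed 3-manifold, as a function of the colors.

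The $S$ and $T$ matrices do not determine a modular category (see, for example, \cite{LT}), so we shall need all of the $J_L$. The following lemma adapts a counting argument of Lov\'asz \cite{Lo}.

\begin{lemma}\label{l:bij}
Let $\B$ and $\B'$ have positive dimensions and $\kappa=1$. If their invariants agree on all closed 3-manifolds, then there is a bijection $\Irr(\B)\to\Irr(\B')$ preserving every $J_L$.
\end{lemma}
\begin{proof}
Let $L$ be a link in a closed, possibly disconnected, manifold. Divide its components into classes of sizes $n_1,\dots,n_k\ge1$. Let $P_j$ be a connected surface of genus $g_j$ with $n_j$ boundary circles. Glue $P_j\times S^1$ to the exterior of $L$ along the $j$-th class, matching fibers with meridians and boundary circles with longitudes. By the Verlinde formula and the gluing axiom, the resulting closed manifold has invariant
\[
\sum_{a_1,\dots,a_k}J_L(a_1,\dots,a_k)\prod_js_{a_j}^{\,2-2g_j-n_j},
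\]
where the components in the $j$-th class have color $a_j$. These numbers agree for $\B$ and $\B'$, for all $g_j\ge0$. On the finite set of positive numbers $s_a$ occurring in the two categories, $s^{n_j-2}$ is a polynomial in $s^{-2}$. Taking linear combinations, we find that the unweighted sums $\sum J_L(a_1,\dots,a_k)$ agree.

Both categories have the same number $\ell=Z_{RT}(T^3)$ of simple objects. Consider links whose components are marked by elements of $\{1,\dots,\ell\}$. They form a commutative monoid under disjoint union of the ambient manifolds. Each $\ell$-tuple of simple objects colors these links, and so defines a character of the monoid. We have just shown that the sum of these characters over all $\ell$-tuples is the same for $\B$ and $\B'$; an unused marking contributes a factor $\ell$ to each side.

Distinct characters are linearly independent. So a tuple listing all simple objects of $\B$ has the same character as some tuple for $\B'$. The entries of the latter are distinct, because two oppositely oriented parallel circles in $S^2\times S^1$ have invariant $\delta_{a,b}$.
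\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cat}]
By \eqref{e:tvrt}, the invariant of $\ZZ(\Vect_G^\omega)$ is the Dijkgraaf-Witten invariant \cite{DW}
\begin{equation}\label{e:dw}
\frac1{|G|}\sum_{\rho:\pi_1M\to G}\langle\rho^*\omega,[M]\rangle,\qquad\omega\in H^3(G;U(1)).
\end{equation}
For trivial $\omega$ this is $Z_G$, which proves one direction of (1).

Conversely, suppose $Z_{RT,\B}$ is a limit of positive state sums. By Theorem~\ref{t:main2} it equals some $Z_G$, and evaluating on $S^3$ gives $\DD=|G|$. By Vafa's theorem there is $n>0$ with $\theta_a^n=1$ for all $a$. Surgery on the $n$-framed unknot has invariant $\kappa^{-1}$. This must be nonnegative, so $\kappa=1$.

Apply Lemma~\ref{l:bij} to $\B$ and $\ZZ(\Vect_G)$. The bijection preserves dimensions, twists and fusion rules, since these are given by framed unknots in $S^3$ and by parallel circles in $S^2\times S^1$. Hence the objects corresponding to $\Rep G\subset\ZZ(\Vect_G)$ span a fusion subcategory $\E\subset\B$ with trivial twists and with $\dim\E=\DD$. By the balancing identity, $\E$ is symmetric. Its dimensions are positive, so Deligne's theorem \cite{De} gives $\E\simeq\Rep G'$ for a group $G'$ of order $\DD$.

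A modular category of dimension $|G'|^2$ that contains $\Rep G'$ as a braided subcategory is braided equivalent to $\ZZ(\Vect_{G'}^\omega)$ for some $\omega$ \cite[\S4.4.10]{DGNO}. The equivalence is ribbon, since a spherical structure with positive dimensions is unique. We must show that $\omega$ is trivial.

Let $\pi$ be a group with $g$ generators and $m$ relators. Represent the relators by a link $L$ in $\#^g(S^1\times S^2)$, and color each component by the regular representation $\sum_{a\in\Irr(\E)}d_a\,a$. Present the manifold by surgery on a $0$-framed unlink. Each surgery circle acts on the strands through it as $\DD^2$ times the projection onto the summands isomorphic to the unit object. In $\Rep G'$ this projection is the average over $G'$. Writing $\chi$ for the regular character and $F_g$ for the free group, we obtain
\[
J_L=\DD^{g-1}|G'|^{-g}\sum_{\rho:F_g\to G'}\ \prod_{j=1}^m\chi(\rho(L_j))=\DD^{m-1}\,|\Hom(\pi,G')| .
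\]
The same computation applies to $\Rep G\subset\ZZ(\Vect_G)$. Since the bijection preserves $J_L$, we get $|\Hom(\pi,G')|=|\Hom(\pi,G)|$.

Take $\pi=\pi_1M$ and compare \eqref{e:dw} with \eqref{e:gauge}. This gives
\[
\sum_{\rho:\pi_1M\to G'}\langle\rho^*\omega,[M]\rangle=|\Hom(\pi_1M,G')| .
\]
Every term on the left has modulus one, so every term equals $1$. Each class in $H_3(G';\mathbb{Z})$ is represented by a closed connected oriented 3-manifold, and $H^3(G';U(1))=\Hom(H_3(G';\mathbb{Z}),U(1))$. Hence $\omega$ is trivial, and (1) is proved.

Part (2) follows from (1) and \eqref{e:tvrt}, because two fusion categories are Morita equivalent if and only if their centers are braided equivalent \cite{ENO}.
\end{proof}

\begin{example}
Let $\B$ be the unitary category of $SU(2)$ at level $k\ge1$. The Turaev-Viro invariant $Z_{TV,\B}=|Z_{RT,\B}|^2$ is nonnegative on every closed 3-manifold. Nevertheless it is not a limit of positive state sums. For $k\ge2$, the center of $\B$ has an object of dimension $2\cos\frac{\pi}{k+2}$, whereas all dimensions in $\ZZ(\Vect_G)$ are integers. For $k=1$ the group would have order two, but the center of $\B$ has an object with twist $i$, and the twists of $\ZZ(\Vect_{\mathbb{Z}/2})$ are $\pm1$.

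No choice of framing helps for $Z_{RT,\B}$ itself. If positive state sums converged to it up to phases depending on the lattice, their limit would be $|Z_{RT,\B}|$. Their squares are again positive state sums, and would converge to $Z_{TV,\B}$.
\end{example}

\end{document}
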